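\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\title{\bf Solitary waves on deep water with constant vorticity:\\ existence up to the extreme wave and non-existence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Steady two-dimensional gravity waves are studied on infinitely deep water with constant vorticity $\omega$, where only solitary waves of small amplitude were known. For every $\omega\neq0$ we construct a connected family of solitary waves joining a laminar flow to an extreme wave, whose crest is a stagnation point and a corner of $120^\circ$. These waves arise as limits of suitably scaled waves on water of finite depth when the vorticity tends to infinity. We also prove that the speed $c$ of every solitary wave on deep water satisfies $g<\omega c<(3-\sqrt3)\,g$. In particular, there are no solitary waves when the vorticity is adverse. This holds for overhanging and non-symmetric waves, and no rate of decay is assumed.
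\end{abstract}

\section{Introduction}

This paper deals with steady gravity waves on a two-dimensional ideal fluid which is infinitely deep, has constant vorticity and has no surface tension. We address two questions: for which values of the vorticity and of the wave speed solitary waves can exist, and whether there is a solitary wave of extreme form.

For irrotational flows the answers are known and depend on the depth. If it is finite, there is a connected family of solitary waves ending in an extreme one (Amick \& Toland 1981a), and the latter has a corner of $120^\circ$ (Amick, Fraenkel \& Toland 1982; Plotnikov 1982). If it is infinite, there are no solitary waves at all. This was proved by Hur (2012) under a decay assumption, which was removed by Ifrim \& Tataru (2020).

The theory of rotational solitary waves is well developed for finite depth. Small waves were constructed by Ter-Krikorov (1962), Hur (2008) and Groves \& Wahl\'en (2008). Global families were obtained by Wheeler (2013, 2015) for unidirectional flows, and by Haziot \& Wheeler (2023) and Chu, Wang \& Zhang (2026) in formulations which admit critical layers. Overhanging solitary waves are due to D\'avila, del Pino, Musso \& Wheeler (2024). Extreme solitary waves with favourable vorticity, again on finite depth, are the subject of the recent preprint arXiv:2612.34052.

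Much less is known for deep water. With constant vorticity $\omega$, linear waves of speed $c$ obey the relation $c^2|k|=g-\omega c$, so that none exist when $\omega c>g$. Near this threshold the motion is approximated by the Benjamin--Ono equation (Ifrim, Rowan, Tataru \& Wan 2022). Rowan \& Wan (2023) proved that solitary waves close to the Benjamin--Ono soliton exist when $\omega c-g$ is positive and sufficiently small, and discussed how their family may end. This is the closest earlier work. To our knowledge, it has remained open whether there are waves of large amplitude, whether an extreme wave exists, and whether the theorem of Ifrim and Tataru extends to any range of speeds when $\omega\ne0$. We answer all three questions in the affirmative.

Our construction rests on an idea of Kozlov, Kuznetsov \& Lokharu (2020). They scaled the problem for finite depth so that a large vorticity becomes equal to one, and found new solitary waves near the resulting limit problem. For their (adverse) sign of vorticity, the scaled gravity tends to zero while the scaled depth stays bounded. We apply this normalisation with the opposite sign. It is known that waves then flatten as the vorticity grows (Constantin, Strauss \& V\u{a}rv\u{a}ruc\u{a} 2021), their amplitude being less than $2g/\omega^2$ (Lokharu, Wahl\'en \& Weber 2023). We show that they do not flatten in the scaled variables. The scaled gravity stays of order one, the bottom recedes to infinity, and the whole family of solitary waves survives in the limit. No centre manifold reduction is available here, and its place is taken by estimates which are independent of the depth and of the amplitude.

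Several other tools are borrowed. The pressure inequality and the monotonicity of the horizontal velocity along the surface follow Varvaruca (2008, 2009), and comparison with laminar flows goes back to Keady \& Norbury (1978). Passing to the limit in connected sets of waves follows Amick \& Toland (1981b). The non-existence proof uses a deep-water version of the flow force flux function, which was introduced by Kozlov, Lokharu \& Wheeler (2021) and adapted to constant vorticity by Haziot \& Wheeler (2023).

The problem and the two main theorems are stated in Subsection 1.1. Section 2 introduces the scaling and the waves on finite depth. Section 3 contains the uniform estimates and the passage to the limit. Theorems 1 and 2 are proved in Sections 4 and 5 respectively.

\subsection{Statement of the problem and formulation of the main results}

We use coordinates $(X,Y)$ moving with the wave, with gravity $g>0$ directed downwards. The free surface $S$ is a simple curve which, outside a bounded set, is the graph of a function tending to zero as $X\to\pm\infty$. The water occupies the domain $\Omega$ below $S$, which is assumed to be locally Lipschitz. The velocity is $(\psi_Y,-\psi_X)$, where $\psi\in C^2(\Omega)\cap C^1(\overline\Omega)$ satisfies
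\begin{subequations}\label{P}
\begin{alignat}{2}
\psi_{XX}+\psi_{YY}+\omega&=0&\qquad&\text{in }\Omega,\\
\psi&=0&&\text{on }S,\\
|\nabla\psi|^2+2gY&=c^2&&\text{on }S,\label{bern}\\
\nabla\psi-(0,\,c-\omega Y)&\to0&&\text{as }|X|+|Y|\to\infty\text{ in }\Omega.\label{inf}
\end{alignat}
\end{subequations}
The curve $S$ is of class $C^2$, except possibly at finitely many stagnation points. By \eqref{bern}, such points can only lie on the line $Y=c^2/(2g)$, and no point of $S$ lies above this line. A \emph{solitary wave} is a solution for which $S$ is not the $X$-axis.

The constant $c$ is the speed of the wave relative to the undisturbed surface. The vorticity is called favourable if $\omega c>0$ and adverse if $\omega c<0$. The problem is unchanged when $\psi$, $\omega$ and $c$ all change sign. We write $C_0(\RR)$ for the space of continuous functions vanishing at infinity, with the uniform norm.

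\begin{theorem}\label{T1}
For every $\omega>0$ there is a compact connected set $\mathcal K\subset(0,\infty)\times C_0(\RR)$ of pairs $(c,\eta)$ which contains $(g/\omega,0)$ and has the following properties:

{\rm(i)} every other element of $\mathcal K$ defines a solitary wave with the surface $Y=\eta(X)$; the function $\eta$ is even and positive, it is smooth with $\eta'<0$ for $X>0$, and $|\eta'|$ is bounded by an absolute constant;

{\rm(ii)} for every $\lambda\in[0,1)$, the set $\mathcal K$ contains a wave for which the fluid speed at the crest is equal to $\lambda c$;

{\rm(iii)} if $\lambda>0$, then $\eta$ is smooth on $\RR$ and $\psi_Y>0$ in $\overline\Omega$;

{\rm(iv)} if $\lambda=0$, then the wave is extreme: $\eta(0)=c^2/(2g)$, the crest is the only stagnation point, and $\eta'(X)\to\mp1/\sqrt3$ as $X\to\pm0$.
\end{theorem}

\begin{theorem}\label{T2}
Let $\omega$ and $c$ be real numbers. If problem \eqref{P} has a solitary wave, then
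\[
g<\omega c<(3-\sqrt3)\,g .
\]
Moreover, $Y>0$ on $S$, $Y=O(X^{-2})$ on $S$ as $X\to\pm\infty$, and
\[
\frac{3(\omega c-g)}{\omega^2}<\max_SY<(6-3\sqrt3)\frac{g}{\omega^2}.
\]
\end{theorem}

Thus the speeds of the waves in $\mathcal K$ fill an interval $(g/\omega,c_*]$ with $c_*<1.268\,g/\omega$. The height of every extreme solitary wave lies between $0.5\,g/\omega^2$ and $0.804\,g/\omega^2$. We do not determine $c_*$, and we do not claim that $\mathcal K$ is a curve or that it contains all solitary waves.

\section{Reformulation of the problem}

Let $\omega$ and $c$ be positive. We make the vorticity and the surface speed at infinity equal to one by putting
\[
x=\omega X/c,\qquad y=\omega Y/c,\qquad \bar\psi=\omega\psi/c^2 .
\]
Dropping the bar and keeping the notation $S$, $\Omega$ and $\eta$, we obtain
\begin{equation}\label{Q}
\Delta\psi=-1\ \text{ in }\Omega,\qquad \psi=0\ \text{ and }\ |\nabla\psi|^2+2\gamma y=1\ \text{ on }S,
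\end{equation}
where $\gamma=g/(\omega c)$. The laminar flow and the deviation from it are
\[
U(y)=y-\tfrac12y^2,\qquad h=\psi-U .
\]
The function $h$ is harmonic and equal to $-U(y)$ on $S$. Condition \eqref{inf} says that $\nabla h\to0$ at infinity.

A bottom at depth $D$ is mapped to the line $y=-d$, where $d=\gamma\omega^2D/g$. For the waves used below we will have $1/2<\gamma<4/3$. Hence letting $\omega\to\infty$ with $g$ and $D$ fixed amounts to letting $d\to\infty$.

\subsection{Waves on water of finite depth}

For $d\ge3$, let $\mathcal W_d$ be the set of pairs $(\gamma,\eta)$ with $0<\gamma<1+1/d$ for which \eqref{Q} has a solution in $\Omega=\{-d<y<\eta(x)\}$, smooth up to the boundary, such that:
\begin{itemize}
\item $h=0$ on $y=-d$, while $\eta\to0$ and $\nabla h\to0$ uniformly as $|x|\to\infty$;
\item $\eta$ and $\psi$ are even in $x$, $\eta>0$, and $\eta'<0$ for $x>0$;
\item $\psi_y>0$ in $\overline\Omega$.
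\end{itemize}
We use the following result of Wheeler (2013, Theorem 1.1; 2015, Corollary 6.1).

\begin{theorem}\label{TW}
For every $d\ge3$ the set $\mathcal W_d$ has a subset $\mathcal C_d$ which is connected in $\RR\times C_0(\RR)$ and contains waves of arbitrarily small amplitude. Moreover, $\mathcal C_d$ contains a sequence along which either $\inf_\Omega\psi_y\to0$ or $\gamma\to0$.
\end{theorem}

In Wheeler's formulation the relative current at infinity is $FU^*$, where the positive profile $U^*$ is fixed and the Froude number $F>1$ varies. For linear $U^*$ our scaling gives a fixed $d$ and $\gamma=(1+1/d)F^{-2}$. The two alternatives above are his stagnation and large Froude number alternatives.

\subsection{Relations on the free surface}

For a wave in $\mathcal W_d$ we write
\[
a=\eta(0),\qquad Q(y)=\sqrt{1-2\gamma y},\qquad q(x)=Q(\eta(x)),\qquad q_0=q(0).
\]
Thus $q$ is the speed on $S$; it increases for $x>0$ and is less than one. Let $s$ be the arclength on $S$, and let $\beta=-\arctan\eta'$, so that $0<\beta<\pi/2$ for $x>0$. The unit tangent and the outward normal are $t=(\cos\beta,-\sin\beta)$ and $n=(\sin\beta,\cos\beta)$. Differentiating $\nabla\psi=qn$ along $S$ and using \eqref{Q}, we get
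\begin{equation}\label{hess}
\psi_{tt}=q\beta_s,\qquad \psi_{tn}=q_s=\frac{\gamma\sin\beta}{q},\qquad \psi_{nn}=-1-q\beta_s ,
\end{equation}
where the subscripts $t$ and $n$ denote components of the Hessian. Since $\psi_x=q\sin\beta$ and $\partial_n\psi_x=\psi_{tn}\cos\beta+\psi_{nn}\sin\beta$, it follows that
\begin{equation}\label{robin}
\partial_n\psi_x=\sigma\psi_x\ \text{ on }S,\qquad \sigma=\frac{\gamma\cos\beta}{q^2}-\frac1q-\beta_s .
\end{equation}
The pressure $p=\frac12-\frac12|\nabla\psi|^2-\gamma y-\psi$ vanishes on $S$, and \eqref{hess} gives
\begin{equation}\label{pn}
\partial_np=q^2\beta_s-\gamma\cos\beta\ \text{ on }S .
\end{equation}

\section{The limit of large vorticity}

\subsection{Estimates independent of the depth}

Throughout this subsection $(\gamma,\eta)\in\mathcal W_d$ with $d\geq3$. The constants $C$, $c_0$ and $c_1$ are positive and absolute.

\begin{lemma}\label{L1}
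We have $a<1$, $-\frac12\le h\le0$ and $\gamma\ge1-a/2>\frac12$.
\end{lemma}

\begin{proof}
The harmonic function $h$ vanishes on the bottom and at infinity, and $h=-U(\eta)\ge-\frac12$ on $S$. If $S$ had a point with $y=1$, then $h$ would attain its minimum there, and so $\partial_nh\le0$. But $U'(1)=0$, so that $\partial_nh=q>0$ at such a point. Hence $a<1$.

Since $U$ increases on $[0,1]$, we get $-U(a)\le h\le0$, and the minimum is attained at the crest. Therefore $h_y\le0$ there, that is, $q_0\le1-a$. Squaring this inequality gives $\gamma\ge1-a/2$.
\end{proof}

\begin{lemma}\label{L2}
On $S$ we have $q^2\beta_s\le\gamma\cos\beta$, and $q\cos\beta$ is non-decreasing for $x>0$. Furthermore,
\begin{gather}
q_0\le\psi_y\le|\nabla\psi|\le Q(y)+a-y\quad\text{in }\overline\Omega,\label{grad}\\
a-\eta(x)\le3|x| .\label{upper}
\end{gather}
\end{lemma}

\begin{proof}
First we show that $p\ge0$. We have $p=0$ on $S$, $p_y=-\gamma$ on the bottom, and $p=-\gamma y+o(1)$ as $|x|\to\infty$. So a negative infimum would be attained at an interior point.

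The matrix $A=D^2\psi+I$ has trace one, and
\[
\nabla p=-A\nabla\psi-(0,\gamma),\qquad \Delta p=2\det A .
\]
At a critical point of $p$, the identity $A^2-A+(\det A)I=0$ yields
\[
|\nabla\psi|^2\det A=\nabla\psi\cdot A\nabla\psi-|A\nabla\psi|^2=-\gamma\psi_y-\gamma^2<0 .
\]
Thus $p$ has no interior minimum, and $p\ge0$. Now \eqref{pn} gives $q^2\beta_s\le\gamma\cos\beta$, and for $x>0$
\[
(q\cos\beta)_s=q^{-1}(\gamma\cos\beta-q^2\beta_s)\sin\beta\ge0 .
\]

In particular, $\psi_y=q\cos\beta\ge q_0$ on $S$. The function $\psi_y$ is harmonic and tends to $1-y$ at infinity. It has no minimum on the bottom, where $\psi_{yy}=-1$. This proves the first inequality in \eqref{grad}.

For the last one, fix $(x,y_1)\in\overline\Omega$ and put $f(y)=[Q(y_1)^2-2\psi(x,y)]^{1/2}$ for $y_1\le y\le\eta(x)$. Since $p\ge0$ and $Q$ decreases, $|\nabla\psi(x,y)|\le f(y)$. Hence $|f'|\le1$, and so $f(y_1)\le f(\eta(x))+a-y_1=Q(y_1)+a-y_1$.

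For $0\le y\le a$ we have $a-y\le Q(y)^2/(2\gamma)\le Q(y)$. Therefore \eqref{grad} implies
\begin{equation}\label{grad2}
|\nabla\psi|\le2Q(y)\quad\text{in }\overline\Omega\cap\{y\ge0\}.
\end{equation}
Let $x_1>0$ and $q_1=q(x_1)$. Integrating $\Delta\psi=-1$ over $\{0<x<x_1,\ \eta(x_1)<y<\eta(x)\}$, we obtain
\[
\frac{q_1^3-q_0^3}{3\gamma}=\int_{\eta(x_1)}^aQ\,\D y\le\int_{S\cap\{0<x<x_1\}}q\,\D s\le\int_0^{x_1}\psi_y(x,\eta(x_1))\,\D x\le2x_1q_1 .
\]
Since $q_1^3-q_0^3\ge q_1(q_1^2-q_0^2)=2\gamma q_1(a-\eta(x_1))$, inequality \eqref{upper} follows.
\end{proof}

The next lemma prevents a plateau from forming at the level of stagnation.

\begin{lemma}\label{L3}
Every $\varphi\in C^1(\overline\Omega)$ with compact support in $\{x>0,\ y>-d\}$ satisfies
\begin{equation}\label{stab}
\int_S\sigma\varphi^2\,\D s\le\int_\Omega|\nabla\varphi|^2\,\D x\,\D y .
\end{equation}
Moreover,
\begin{equation}\label{lower}
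q(x)^2\ge c_0\min\{|x|,1\}.
\end{equation}
\end{lemma}

\begin{proof}
The harmonic function $V=\psi_x$ is positive on $S\cap\{x>0\}$, and it vanishes on the axis $x=0$, on the bottom and at infinity. Hence $V>0$ for $x>0$, $y>-d$. We multiply $\Delta V=0$ by $\varphi^2/V$, integrate by parts and use \eqref{robin}. This gives \eqref{stab}, because $\nabla V\cdot\nabla(\varphi^2/V)\le|\nabla\varphi|^2$.

Since $q$ increases, it suffices to bound $\delta=q(r)^2/r$ from below for $0<r\le1$. We may suppose that $\delta\le1/16$. Then $q\le1/4$ and $a-\eta\le q^2/(2\gamma)\le r$ on $(0,r)$.

Fix a non-zero $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$. Fix also a smooth $\chi_1$ which is equal to one on $[-1,\infty)$ and to zero on $(-\infty,-2]$. For $\varphi=\chi(x/r)\chi_1((y-a)/r)$, the right-hand side of \eqref{stab} is at most $C$, and $\varphi=\chi(x/r)$ on $S$.

On this part of $S$ we have $\D s\le\D x+\gamma^{-1}q\,\D q$, and therefore
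\[
\sigma\,\D s\ge\frac{\gamma-q}{q^2}\,\D x-\frac{\D q}{\gamma}-\D\beta .
\]
The integrals of $\chi(x/r)^2$ against $\D q/\gamma$ and $\D\beta$ are bounded by $C$. For the second one this follows by integration by parts, since $|\beta|<\pi/2$. Finally, $(\gamma-q)/q^2\ge1/(4\delta r)$. Hence $(4\delta)^{-1}\int_0^1\chi^2\le C$, as required.
\end{proof}

\begin{lemma}\label{L4}
We have $\cos\beta\ge c_1$ on $S$. In particular, $|\eta'|\le1/c_1$.
\end{lemma}

\begin{proof}
Let $x_1>0$, $q_1=q(x_1)$ and $\varepsilon=\cos\beta(x_1)$. We may suppose that $\varepsilon<1/2$ and $4\varepsilon^2<c_0$. By Lemma \ref{L2}, $q\cos\beta\le\varepsilon q_1$ on $[0,x_1]$, and in particular $q_0\le\varepsilon q_1$. So there is $x_2\in(0,x_1)$ with $q(x_2)=2\varepsilon q_1$, and \eqref{lower} gives $x_2\le4\varepsilon^2q_1^2/c_0$.

On $(x_2,x_1)$ we have $\cos\beta\le1/2$, whence
\[
q'=\frac{\gamma\sin\beta}{q\cos\beta}\ge\frac1{4\varepsilon q_1}.
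\]
Thus $x_1-x_2\le4\varepsilon q_1^2$. By \eqref{upper} and $\gamma<4/3$,
\[
\tfrac34q_1^2\le q_1^2-q_0^2\le8x_1\le32\,(\varepsilon+\varepsilon^2/c_0)\,q_1^2 ,
\]
which bounds $\varepsilon$ from below.
\end{proof}

\begin{lemma}\label{L5}
Let $\delta>0$, and let $z_1$ be a point of $S$ at which $q\ge\delta$. In a neighbourhood of $z_1$ whose size depends only on $\delta$, all derivatives of $\eta$ and $\psi$ are bounded by constants depending only on $\delta$ and their order.
\end{lemma}

\begin{proof}
By Lemma \ref{L4}, $q^2$ is uniformly Lipschitz. Hence $\psi_y\ge c_1\delta/2$ on $S\cap B_\rho(z_1)$, where $\rho=\rho(\delta)\le1$. The function $\psi_y$ is positive and harmonic, and $S$ is a uniformly Lipschitz graph. So the harmonic measure of $S\cap B_\rho(z_1)$ in $\Omega\cap B_\rho(z_1)$ is bounded below in $\Omega\cap B_{\rho/2}(z_1)$, and the same is true for $\psi_y$. The gradient of $\psi$ is bounded there by \eqref{grad}.

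We may therefore write $y=H(x,\zeta)$, where $\zeta=\psi$, with $H_x$, $H_\zeta$ and $1/H_\zeta$ bounded in terms of $\delta$. Problem \eqref{Q} becomes
\[
\Big(\frac{H_x}{H_\zeta}\Big)_x-\Big(\frac{1+H_x^2}{2H_\zeta^2}\Big)_\zeta=1\ \text{ for }\zeta<0,\qquad
-\frac{1+H_x^2}{2H_\zeta^2}=\gamma H-\frac12\ \text{ for }\zeta=0 .
\]
Differentiation in $x$ shows that $\operatorname{div}(B\nabla H_x)=0$, with the conormal condition $(B\nabla H_x)_2=\gamma H_x$ on $\zeta=0$. Here
\[
B=H_\zeta^{-3}\begin{pmatrix}H_\zeta^2&-H_xH_\zeta\\-H_xH_\zeta&1+H_x^2\end{pmatrix}
\]
is bounded and uniformly positive definite.

The De Giorgi--Nash estimate bounds a H\"older norm of $H_x$ up to the boundary, and so it bounds $\eta$ in $C^{1,\alpha}$ for some $\alpha>0$. The Schauder estimate for the Dirichlet problem then bounds $\psi$ in $C^{1,\alpha}$, and hence $B$ in $C^\alpha$. The Schauder estimate for the conormal problem now bounds $H_x$ in $C^{1,\alpha}$. Repeating the last two steps completes the proof.
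\end{proof}

\subsection{Passage to the limit}

\begin{theorem}\label{T4}
Let $(\gamma_j,\eta_j)\in\mathcal W_{d_j}$, where $d_j\to\infty$. Then a subsequence converges in $\RR\times C_0(\RR)$ to a pair $(\gamma,\eta)$ with $1/2\le\gamma\le1$. Either $(\gamma,\eta)=(1,0)$, or $\eta$ is the profile of a solitary wave on deep water.

In the second case $\eta$ is even, positive and smooth wherever $q>0$, and $\eta'<0$ for $x>0$. Moreover, $\psi_y>0$ in $\overline\Omega$, except at the crest when $q_0=0$. The estimates \eqref{grad}--\eqref{lower}, the bound $q^2\beta_s\le\gamma\cos\beta$ and Lemma \ref{L4} remain valid.
\end{theorem}

\begin{proof}
By Lemmas \ref{L1} and \ref{L4}, we may assume that $\gamma_j\to\gamma\in[1/2,1]$ and that $\eta_j\to\eta$ locally uniformly. The limit is even, Lipschitz and non-increasing for $x>0$, with $0\le\eta\le1$ and $\gamma\ge1-\eta(0)/2$. By \eqref{grad}, we may also assume that the functions $\psi_j$, extended by zero above the surface, converge locally uniformly to a function $\psi$.

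By \eqref{lower}, $q>0$ for $x\ne0$. Lemma \ref{L5} shows that the convergence is smooth near every surface point with $q>0$. Thus $\psi$ solves \eqref{Q} in $\Omega=\{y<\eta(x)\}$, the function $h$ is bounded, and the listed estimates hold in the limit. If $q_0=0$, then \eqref{grad2} shows that $\nabla\psi$ tends to zero at the crest. So $\psi\in C^1(\overline\Omega)$ in all cases. The assertion about $\psi_y$ follows from Lemma \ref{L4} and the strong maximum principle.

The main point is to prove that $\eta_\infty=\lim_{x\to\infty}\eta(x)$ is zero. By \eqref{lower}, the bounds of Lemma \ref{L5} are uniform for $|x|\ge1$. Every limit of horizontal translates of $h$, as $|x|\to\infty$, is therefore a bounded harmonic function in the half-plane $y<\eta_\infty$ with constant boundary values. Such a function is constant. Together with the interior estimate $|\nabla h|\le C/\operatorname{dist}(\cdot,S)$, this shows that $\nabla h\to0$ at infinity in $\Omega$. Likewise, $\beta$ and $\beta_s$ tend to zero.

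Consequently $q$ tends to $q_\infty=1-\eta_\infty>0$. The Bernoulli condition gives $(1-\eta_\infty)^2=1-2\gamma\eta_\infty$. If $\eta_\infty>0$, then
\[
\eta_\infty=2(1-\gamma),\qquad \gamma<1,\qquad q_\infty=2\gamma-1 ,
\]
and so
\[
\sigma\to\frac{\gamma-q_\infty}{q_\infty^2}=\frac{1-\gamma}{q_\infty^2}>0\quad\text{as }x\to\infty .
\]
Take $\varphi=\chi(x/R-1)\chi_1(y/R)$ in \eqref{stab}, with $\chi$ and $\chi_1$ as in Lemma \ref{L3}. As $R\to\infty$, the left-hand side grows like $R$, while the right-hand side stays bounded. This contradiction proves that $\eta_\infty=0$.

The functions $\eta_j$ are positive and decreasing for $x>0$, so their convergence to $\eta$ is uniform on $\RR$. If $\eta\equiv0$, then the inequality $\gamma\ge1-\eta(0)/2$ gives $\gamma=1$. Otherwise $\psi_x$ is harmonic and non-negative for $x>0$, and it does not vanish identically. Hence it is positive in $\Omega\cap\{x>0\}$. By Hopf's lemma and \eqref{robin}, it cannot vanish on $S\cap\{x>0\}$ either. Thus $\eta'<0$ for $x>0$, and $\eta>0$.
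\end{proof}

\section{Proof of Theorem 1}

Let $\mathcal M$ be the product of $[1/2,4/3]$ and the set of functions $\eta:\RR\to[0,1]$ with Lipschitz constant at most $1/c_1$. With the topology of locally uniform convergence, $\mathcal M$ is a compact metrisable space. By Lemmas \ref{L1} and \ref{L4}, it contains $\mathcal C_d$ for all $d\ge3$. The closure $\mathcal K_d$ of $\mathcal C_d$ in $\mathcal M$ is compact and connected.

By Theorem \ref{TW}, $\mathcal K_d$ contains a point with $\eta=0$. Lemma \ref{L1} excludes the alternative $\gamma\to0$, and $\inf\psi_y=q_0$ by \eqref{grad}. Hence $\mathcal K_d$ also contains a point with $2\gamma\eta(0)=1$.

Along some sequence $d_j\to\infty$, the sets $\mathcal K_{d_j}$ converge in the Hausdorff metric. The limit $\mathcal K'$ is compact and connected, and it contains points of both kinds just described. Each point of $\mathcal K'$ is the limit of a sequence of waves from $\mathcal C_{d_j}$, so Theorem \ref{T4} applies to it. In particular, $(1,0)\in\mathcal K'$, and all other points of $\mathcal K'$ are solitary waves on deep water.

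The profiles in $\mathcal K'$ are even, decrease for $x>0$ and vanish at infinity. Therefore locally uniform convergence within $\mathcal K'$ is uniform, and $\mathcal K'$ is compact and connected in $\RR\times C_0(\RR)$. The continuous function $q_0=[1-2\gamma\eta(0)]^{1/2}$ takes the values $0$ and $1$ on $\mathcal K'$, and hence all values between them.

We return to the original variables by putting $c=g/(\omega\gamma)$ and multiplying lengths by $c/\omega$. This maps $\mathcal K'$ continuously onto a set $\mathcal K$ with properties (i)--(iii), where $\lambda=q_0$.

It remains to find the angle at the crest when $q_0=0$. We use the theorem of Varvaruca \& Weiss (2012, Theorem A) in the following special case. Suppose that, near the origin, $\phi$ is positive below a Lipschitz graph which passes through the origin and is smooth and lies in $\{y<0\}$ elsewhere. Suppose that $\Delta\phi$ is constant and $|\nabla\phi|^2\le C|y|$ below the graph, and that $\phi=0$ and $|\nabla\phi|^2=-y$ on it. Then the graph either is horizontally flat at the origin or has one-sided derivatives $\mp1/\sqrt3$ at $x=\pm0$. (The remaining alternative of that theorem, a horizontal cusp, is impossible for a graph.)

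After moving the origin to the crest, $\phi=-\psi/\sqrt{2\gamma}$ satisfies these hypotheses by \eqref{grad2}. Inequality \eqref{lower} now reads $2\gamma(a-\eta(x))\ge c_0|x|$ for $|x|\le1$, which excludes the flat case. Hence the functions $\eta_r(x)=(\eta(rx)-a)/r$ converge locally uniformly to $-|x|/\sqrt3$ as $r\to0$.

Finally, Lemmas \ref{L2}--\ref{L4} give $\eta''=-\beta_s/\cos^3\beta\ge-C/x$ for $0<x\le1$. So $\eta_r''\ge-2C$ on $[1/2,2]$. A uniformly convergent family with second derivatives bounded below has convergent derivatives at interior points where the limit is differentiable. Therefore $\eta'(r)=\eta_r'(1)\to-1/\sqrt3$, which proves (iv). \qed

\section{Proof of Theorem 2}

Consider an arbitrary solitary wave in the sense of Subsection 1.1, in the original variables. For $\Lambda>\max_SY$, put
\[
b_\Lambda(X,Y)=\frac{\Lambda-Y}{X^2+(\Lambda-Y)^2}.
\]
This function is positive and harmonic in $\overline\Omega$, and it vanishes at infinity.

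\begin{lemma}\label{L6}
Let $f\in C^1(\overline\Omega)$ be harmonic in $\Omega$. Suppose that $\nabla f\to0$ at infinity in $\Omega$ and that $f\to0$ at infinity along $S$. Then $f\to0$ at infinity in $\Omega$.
\end{lemma}

\begin{proof}
The condition on $\nabla f$ gives $f=o(|X|+|Y|)$. For $\varepsilon>0$, choose $M$ so that $|f|\le\varepsilon+Mb_\Lambda$ on $S$. The positive part of $|f|-\varepsilon-Mb_\Lambda$, extended by zero, is subharmonic in the half-plane $Y<\Lambda$. It vanishes on the boundary and grows sublinearly, so it is zero by the Phragm\'en--Lindel\"of theorem.
\end{proof}

\subsection{The flux function}

Let $u(Y)=c-\omega Y$ and $h=\psi-cY+\frac12\omega Y^2$. By Lemma \ref{L6}, $h\to0$ at infinity. The function $w=h_Y+\ii h_X$ is holomorphic in $Z=X+\ii Y$. Since $\Omega$ is simply connected, we may define
\[
\Phi=\operatorname{Im}\int w^2\,\D Z .
\]
This function is harmonic and belongs to $C^1(\overline\Omega)$. Its gradient vanishes at infinity, and
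\begin{equation}\label{PhiY}
\Phi_Y=h_Y^2-h_X^2 .
\end{equation}

Write $w=W-u$, where $W=\psi_Y+\ii\psi_X$. Along $S$ the form $W\,\D Z$ is real, because its imaginary part is $\D\psi$. Hence $W^2\,\D Z=|W|^2\,\D\overline Z$, and
\[
\D\Phi=(u^2-|W|^2)\,\D Y=[\,2(g-\omega c)Y+\omega^2Y^2\,]\,\D Y\quad\text{along }S .
\]
We choose the constant of integration so that
\begin{equation}\label{PhiS}
\Phi=P(Y):=(g-\omega c)Y^2+\tfrac13\omega^2Y^3\quad\text{on }S .
\end{equation}
Then $\Phi\to0$ at infinity by Lemma \ref{L6}. In particular, the maximum principle applies to both $h$ and $\Phi$.

\begin{lemma}\label{L7}
The function $P(Y)$ takes both signs on $S$.
\end{lemma}

\begin{proof}
The polynomial $P$ is not zero, because $g>0$, and $Y$ is not constant on the connected set $S$. Hence $\Phi\not\equiv0$. If $P(Y)$ did not change sign on $S$, then $|\Phi|$ would be a positive harmonic function in $\Omega$. Since $\Omega$ contains a lower half-plane, Harnack's inequality would give
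\[
\liminf_{Y\to-\infty}|Y\,\Phi(0,Y)|>0 .
\]
On the other hand, $h\to0$ at infinity, so the interior gradient estimate gives $\nabla h(0,Y)=o(1/|Y|)$. Integrating \eqref{PhiY} from $-\infty$, we obtain $\Phi(0,Y)=o(1/|Y|)$, which is a contradiction.
\end{proof}

\subsection{Bounds for the speed and the height}

Suppose that $\omega c\le g$. By Lemma \ref{L7}, $P$ is negative somewhere on $S$. This requires $\omega\ne0$ and $Y<-3(g-\omega c)/\omega^2$, and $P$ is strictly increasing on this ray. Hence $\Phi$ attains its negative minimum over $\overline\Omega$ at a lowest point of $S$.

The half-plane below this point lies in $\Omega$, so Hopf's lemma gives $\Phi_Y<0$ there. However, $Y<0$ at this point, and so $S$ is smooth there and has a horizontal tangent. Thus $h_X=\psi_X=0$, and \eqref{PhiY} gives $\Phi_Y\ge0$. This contradiction proves that $\omega c>g$.

We may now assume that $\omega$ and $c$ are positive and use the variables of Section 2, with $0<\gamma<1$. Let $a=\max_Sy$. In these variables $P$ is a positive multiple of $y^2[y-3(1-\gamma)]$. Lemma \ref{L7} and the Bernoulli condition give
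\begin{equation}\label{a}
3(1-\gamma)<a\le\frac1{2\gamma}.
\end{equation}

We claim that $a\le1$. Otherwise, follow $S$ from $x=-\infty$ to its first point with $y=1$. This arc contains no stagnation points, because these lie at the level $1/(2\gamma)>1$. So $\partial_n\psi$ is positive along the whole arc, as it is near infinity. At the end point $h$ attains its minimum $-\frac12$, whereas $\partial_nh=\partial_n\psi>0$. This is impossible, and the claim follows.

Thus \eqref{a} yields $\gamma>2/3$ and $6\gamma(1-\gamma)<1$. Together these imply $\gamma>(3+\sqrt3)/6$, that is, $\omega c/g<3-\sqrt3$. In the original variables \eqref{a} becomes
\[
\frac{3(\omega c-g)}{\omega^2}<\max_SY\le\frac{c^2}{2g}<(6-3\sqrt3)\frac g{\omega^2}.
\]

\subsection{Positivity and decay}

Suppose that $S$ has a point with $y\le0$, and let $y_0\le0$ be the minimum of $y$ on $S$. Since $U$ increases on $(-\infty,1]$ and $a\le1$, the non-constant function $h$ attains its maximum $-U(y_0)\ge0$ at a lowest point of $S$. Hopf's lemma gives $\psi_y>1-y_0$ there. Therefore $1-2\gamma y_0>(1-y_0)^2$, that is, $2(1-\gamma)y_0>y_0^2$. This is false for $y_0\le0$, and so $y>0$ on $S$.

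Let $m=-h$ and $\kappa=(1-\gamma)/2$. On $S$ we have $y/2\le m\le y$. Outside a bounded part of $S$ we also have $\partial_n\psi=Q(y)$, and hence, after enlarging this part,
\[
\partial_nm\le1-y-Q(y)=-(1-\gamma)y+O(y^2)\le-\kappa m .
\]
Take $b=b_\Lambda(x,y)$ with $\Lambda=1+1/\kappa$. Then $|\nabla b|=b/(\Lambda-y)\le\kappa b$ in $\overline\Omega$. Choose $M$ so that $m\le Mb$ on the bounded part of $S$.

The harmonic function $m-Mb$ vanishes at infinity. If it had a positive maximum, this would be attained on the remaining part of $S$. But at such a point $\partial_n(m-Mb)\le-\kappa(m-Mb)<0$, which is impossible. Hence $y\le2m\le2Mb=O(x^{-2})$ on $S$. \qed

\section*{References}
\small
\begin{description}\itemsep0pt
\item Amick, C. J., Fraenkel, L. E. \& Toland, J. F. 1982 On the Stokes conjecture for the wave of extreme form. \emph{Acta Math.} 148.
\item Amick, C. J. \& Toland, J. F. 1981a On solitary water-waves of finite amplitude. \emph{Arch. Ration. Mech. Anal.} 76.
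\item Amick, C. J. \& Toland, J. F. 1981b On periodic water-waves and their convergence to solitary waves in the long-wave limit. \emph{Phil. Trans. R. Soc. Lond.} A 303.
\item Chu, J., Wang, Z. \& Zhang, Y. 2026 Large-amplitude steady solitary water waves with general vorticity. arXiv:2603.19699.
\item Constantin, A., Strauss, W. \& V\u{a}rv\u{a}ruc\u{a}, E. 2021 Large-amplitude steady downstream water waves. \emph{Comm. Math. Phys.} 387.
\item D\'avila, J., del Pino, M., Musso, M. \& Wheeler, M. H. 2024 Overhanging solitary water waves. arXiv:2409.01182.
\item \emph{Extreme solitary water waves with favorable vorticity.} 2026 Preprint, arXiv:2612.34052.
\item Groves, M. D. \& Wahl\'en, E. 2008 Small-amplitude Stokes and solitary gravity water waves with an arbitrary distribution of vorticity. \emph{Physica} D 237.
\item Haziot, S. V. \& Wheeler, M. H. 2023 Large-amplitude steady solitary water waves with constant vorticity. \emph{Arch. Ration. Mech. Anal.} 247.
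\item Hur, V. M. 2008 Exact solitary water waves with vorticity. \emph{Arch. Ration. Mech. Anal.} 188.
\item Hur, V. M. 2012 No solitary waves exist on 2D deep water. \emph{Nonlinearity} 25.
\item Ifrim, M., Rowan, J., Tataru, D. \& Wan, L. 2022 The Benjamin--Ono approximation for 2D gravity water waves with constant vorticity. \emph{Ars Inven. Anal.}
\item Ifrim, M. \& Tataru, D. 2020 No solitary waves in 2D gravity and capillary waves in deep water. \emph{Nonlinearity} 33.
\item Keady, G. \& Norbury, J. 1978 Waves and conjugate streams with vorticity. \emph{Mathematika} 25.
\item Kozlov, V., Kuznetsov, N. \& Lokharu, E. 2020 Solitary waves on constant vorticity flows with an interior stagnation point. \emph{J. Fluid Mech.} 904; arXiv:1904.00401.
\item Kozlov, V., Lokharu, E. \& Wheeler, M. H. 2021 Nonexistence of subcritical solitary waves. \emph{Arch. Ration. Mech. Anal.} 241.
\item Lokharu, E., Wahl\'en, E. \& Weber, J. 2023 On the amplitude of steady water waves with favorable constant vorticity. \emph{J. Math. Fluid Mech.} 25.
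\item Plotnikov, P. I. 1982 Proof of the Stokes conjecture in the theory of surface waves. \emph{Dinamika Sploshn. Sredy} 57.
\item Rowan, J. \& Wan, L. 2023 Two dimensional solitary water waves with constant vorticity, Part I: the deep gravity case. arXiv:2305.04483.
\item Ter-Krikorov, A. M. 1962 The solitary wave on the surface of a turbulent liquid. \emph{USSR Comput. Math. Math. Phys.} 1.
\item Varvaruca, E. 2008 On some properties of traveling water waves with vorticity. \emph{SIAM J. Math. Anal.} 39.
\item Varvaruca, E. 2009 On the existence of extreme waves and the Stokes conjecture with vorticity. \emph{J. Differential Equations} 246.
\item Varvaruca, E. \& Weiss, G. S. 2012 The Stokes conjecture for waves with vorticity. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 29.
\item Wheeler, M. H. 2013 Large-amplitude solitary water waves with vorticity. \emph{SIAM J. Math. Anal.} 45.
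\item Wheeler, M. H. 2015 The Froude number for solitary water waves with vorticity. \emph{J. Fluid Mech.} 768.
\end{description}

\end{document}
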